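\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}

\title{Profinitely dense stable subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the mapping class group of every closed orientable surface of sufficiently large genus has a convex cocompact, or equivalently stable, subgroup that is dense in the profinite topology. Reid's question of whether convex cocompact subgroups are separable therefore has a negative answer. The proof also gives a hyperbolic surface-by-surface group that cannot be cubulated.
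\end{abstract}

\maketitle

\section{Introduction}

A subgroup $H$ of a group $G$ is \emph{separable} if it is an intersection of finite index subgroups, that is, if it is closed in the profinite topology. At the other extreme, $H$ is \emph{profinitely dense} if it maps onto every finite quotient of $G$.

In the presence of negative curvature, the natural candidates for separability are the quasiconvex subgroups. They are separable in every cubulated hyperbolic group \cite{Agol,HW}. In a general finitely generated group their role is played by the \emph{stable} subgroups of Durham and Taylor \cite{DT}. Mineh and Spriano \cite{MS} proved that if a group has the Morse local-to-global (MLTG) property and its stable subgroups are separable, then so are all products of stable subgroups. They applied this to virtually special groups, where it has since been extended by Shepherd \cite{Shepherd}.

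The motivating examples for both stability and the MLTG property are mapping class groups. These are residually finite \cite{Grossman} and MLTG \cite{RST}, and their stable subgroups are the convex cocompact subgroups of Farb and Mosher \cite{DT,FM}. Whether they satisfy the remaining hypothesis of Mineh and Spriano is a question of Reid from 2006 \cite[Question~3.5]{Reid}: are convex cocompact subgroups of mapping class groups separable?

The known results point towards a positive answer. Virtually cyclic subgroups are separable \cite{LM}, and Hagen and Sisto found separable convex cocompact free subgroups of higher rank \cite{HS}. Behrstock, Hagen, Martin and Sisto \cite{BHMS} showed that the answer would be positive if all hyperbolic groups were residually finite. A hyperbolic group that is not residually finite has recently been announced \cite{OpenAI} (see also \cite{ST}). This does not decide Reid's question, and such a group cannot embed in a mapping class group. Our main theorem is that separability fails in the strongest possible way.

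\begin{thm}\label{thm:main}
Let $F$ be a closed orientable surface of sufficiently large genus. Then $\Mod(F)$ has a convex cocompact subgroup that is profinitely dense. In particular, not every convex cocompact subgroup of $\Mod(F)$ is separable.
\end{thm}

Our subgroups are free products of closed surface groups and a free group, and we do not estimate the genus. We leave Reid's question open for free subgroups and in small genus. The failure of separability already takes place inside the fundamental group of a surface bundle, and the proof gives the following.

\begin{cor}\label{cor:cube}
There is a closed surface bundle over a surface whose fundamental group is hyperbolic, $\operatorname{CAT}(0)$ and residually finite, but has a non-separable quasiconvex subgroup. This group does not act properly and cocompactly on a $\operatorname{CAT}(0)$ cube complex.
\end{cor}

The obstruction to separability is arithmetic. Suppose that three curves in a projective surface $X$ carry the sides of a null-homotopic triangle. The Galois group moves this triangle, and so produces relations between the profinite completions of the three curve groups. On the other hand, when these groups are stable, the local-to-global arguments of \cite{MS} show that suitable finite index subgroups of them generate a stable free product. The two facts are incompatible with separability. The use of Galois actions to compare discrete and profinite fundamental groups goes back to Serre \cite{Serre64}.

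To run this argument in a mapping class group, we need $X$ to be a holomorphic surface bundle with hyperbolic fundamental group, containing a triangle of multisections. Most of the paper builds such a surface. As in the examples of Kodaira and Atiyah \cite{Kodaira,Atiyah}, it is a cover of a product of curves branched over disjoint graphs of automorphisms. Gromov observed that such covers are nonpositively curved \cite{Gromov}, so the task is to destroy all flats. The idea of obtaining atoroidal bundles from complicated multisections of a product is due to Thurston and, in another form, to Wright. Both are recorded in \cite{KL24}, where Kent and Leininger construct atoroidal surface bundles; see also \cite{DDLRS}. In Section~\ref{sec:blocking} we use a probabilistic argument to find disjoint graphs that meet every flat of $\HH\times\HH$. In Section~\ref{sec:surface} we build the cover, and in Section~\ref{sec:galois} we prove the main theorem.

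\section{Preliminaries}

Let $F$ be a closed orientable surface of genus at least two, possibly with a marked point $*$. A finitely generated subgroup of its mapping class group is \emph{convex cocompact} if its orbits in Teichm\"uller space are quasiconvex. It is equivalent that its orbit map to the curve graph is a quasi-isometric embedding \cite{KL08,Ham}, or that it is stable \cite{DT}. Here a subgroup is \emph{stable} if the geodesics joining its elements in a Cayley graph are uniformly Morse and stay uniformly close to it. If an extension of a group by the closed surface group $\pi_1F$ is hyperbolic, then its monodromy has finite kernel and convex cocompact image \cite[Theorem~1.2]{FM}. We use the MLTG property only through the next lemma.

\begin{lemma}\label{lem:free}
Let $L_1,\dots,L_k$ be residually finite stable subgroups of an MLTG group, with pairwise trivial intersections. There are finite index subgroups $L_i'\leqslant L_i$ that generate a stable subgroup isomorphic to $L_1'*\dots*L_k'$.
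\end{lemma}

\begin{proof}
We use two lemmas from \cite[Section~2]{MS}. First, as the intersections are trivial, the Gromov products $\langle x,y\rangle_1$ with $x\in L_i$, $y\in L_j$ and $i\neq j$ are bounded. Second, a concatenation of sufficiently long uniformly Morse geodesics, with bounded Gromov products at the corners, is a uniform Morse quasigeodesic. Choose each $L_i'$ to contain no short nontrivial elements. Every reduced word of the free product then labels a long uniform Morse quasigeodesic, which stays uniformly close to $\langle L'_1,\dots,L'_k\rangle$.
\end{proof}

Throughout, $\HH$ is the hyperbolic plane and
\[
\Delta=\langle a,b\mid a^7=b^7=(ab)^7=1\rangle\leqslant\PSL_2(\RR)
\]
is the $(7,7,7)$ triangle group. We write $E$ for its set of elements of order $7$, which are all its nontrivial torsion elements, and $z_e$ for the fixed point of $e\in E$. A \emph{level} is a torsion-free normal subgroup of finite index in $\Delta$.

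Let $\omega=2\cos(\pi/7)$. Lifts of $1,a,b,ab$ to $\SL_2(\RR)$ form a $\ZZ[\omega]$-basis of an order in a quaternion algebra over $\mathbb{Q}(\omega)$, and this order contains all lifts of elements of $\Delta$. Let $\cQ$ be the set of sufficiently large primes $q\equiv-1\pmod 7$. These split in $\ZZ[\omega]$, so reduction modulo a prime above $q$ gives a homomorphism
\[
\Delta\to Q_q=\PSL_2(\FF_q),\qquad g\mapsto\bar g.
\]
We call its kernel $\Gamma_q$.

\begin{lemma}\label{lem:congruence}
The following hold.
\begin{enumerate}
\item If $g\neq1$ has word length $n$, the product of the primes $q\in\cQ$ with $g\in\Gamma_q$ is $e^{O(n)}$. Hence there is $c_0>0$ such that every nontrivial element of $\Gamma_q$ moves every point of $\HH$ by at least $c_0\log q$.
\item A proper subgroup of $Q_q$ has at most one subgroup of order $7$.
\item The map $\Delta\to Q_q$ is onto, and $\Gamma_q$ is a level.
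\end{enumerate}
\end{lemma}

\begin{proof}
Lift $g$ to the order. Each of $g-1$ and $g+1$ has a nonzero coordinate, of norm $e^{O(n)}$, and $q$ divides one of these two norms if $g\in\Gamma_q$. This gives (1), since $\Gamma_q$ is normal and $\Delta$ is cocompact. As $7$ divides $q+1$, Dickson's classification shows that a proper subgroup of order divisible by $7$ lies in a dihedral group, which gives (2). For large $q$ the elements $a,b,ab$ and $[a,b]$ survive in $Q_q$, so (3) follows from (2).
\end{proof}

Let $\cG$ be the space of complete unoriented geodesics of $\HH$. A \emph{pair} is an element $(\ell,m)\in\cG\times\cG$. A \emph{crossing} is a triple $(g,\ell,m)$, with $g\in\Delta$, such that $g\ell$ meets $m$ transversely. The group $\Delta\times\Delta$ acts on pairs, and on crossings by $(u,v)\cdot(g,\ell,m)=(vgu^{-1},u\ell,vm)$.

\begin{defn}[Periodic, independent, blocking]
A subset of $\Delta$ is \emph{periodic} if it is a union of cosets of a level $\Gamma$. A set of pairs or crossings is \emph{periodic} if it is invariant under $\Gamma\times\Gamma$ for a level $\Gamma$. In both cases $\Gamma$ is a \emph{period}.

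A set $\cO$ of crossings \emph{covers} a set $\cF$ of pairs if for every $(\ell,m)\in\cF$ there is $g$ with $(g,\ell,m)\in\cO$. For $A\subseteq\Delta$, we write $\cO|A$ for the set of crossings in $\cO$ with $g\in A$. The set $A$ \emph{blocks} $\cF$ if the set of all crossings with $g\in A$ covers $\cF$. It is \emph{blocking} if it blocks all pairs, and \emph{independent} if $A\cap EA=\emptyset$.
\end{defn}

\begin{lemma}\label{lem:delta}
The set $\Delta$ is blocking.
\end{lemma}

\begin{proof}
Suppose that no translate of $\ell$ crosses $m$. We first find a geodesic $\ell_0$ that is crossed by none of its translates. If $\ell$ is not one, consider the family of translates of $\ell$ joined to $\ell$ by a chain of crossing translates. Its union is connected and misses $m$, so its closed convex hull has a boundary geodesic $\ell_0$. A geodesic that crosses $\ell_0$ crosses a member of the family. A translate of $\ell$ crossing $\ell_0$ would therefore belong to the family, which is absurd. So no translate of $\ell_0$ crosses a translate of $\ell$, and hence none crosses $\ell_0$.

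The geodesic $\ell_0$ contains no point $z_e$, so it crosses an edge of the triangular tessellation. Let $e,e'\in E$ fix the ends of this edge; they generate $\Delta$. The side of $\ell_0$ containing $z_{e'}$ is disjoint from its images under nontrivial elements of $\langle e\rangle$, and symmetrically. By ping-pong $\Delta\cong\ZZ/7*\ZZ/7$, a contradiction.
\end{proof}

We need a quantitative form of covering. Geodesics are parametrised at unit speed, and the angle between two crossing geodesics is taken in $(0,\pi/2]$.

\begin{defn}[Dense cover]
Let $r\geq1$. We say that $\cO$ covers $\cF$ \emph{$r$-densely} if for every parametrised pair in $\cF$ there is $g\in\Delta$ with the following property. Whenever $(\ell,m)\in\cF$ has initial tangent vectors within $1/r$ of those of the given pair, we have $(g,\ell,m)\in\cO$, and $g\ell(s)=m(t)$ with $|s|,|t|\leq r$, at an angle of at least $1/r$.
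\end{defn}

A geodesic is \emph{minimal} if it lies in a minimal nonempty closed $\Delta$-invariant subset of $\cG$. It then lies in a minimal closed $\Gamma$-invariant subset for every level $\Gamma$. By cocompactness, every nonempty closed invariant subset of $\cG$ contains a minimal one.

\begin{lemma}\label{lem:compact}
The following hold.
\begin{enumerate}
\item Let $\cF$ be a closed set of pairs, and let $\cO_1\subseteq\cO_2\subseteq\cdots$ be sets of crossings, open in $\Delta\times\cF$, whose union covers $\cF$. If all these sets have a common period, then some $\cO_j$ covers $\cF$ $r$-densely for some $r$.
\item Let $A_1\subseteq A_2\subseteq\cdots$ be periodic subsets of $\Delta$. Suppose that for all minimal $\ell$ and $m$, some $A_j$ blocks $\Delta\ell\times\Delta m$. Then some $A_j$ is blocking.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the Lebesgue number lemma, since the parametrised pairs in $\cF$ form a compact space modulo the period. For (2), let $\cF_j$ be the union of the $\Delta\times\Delta$-translates of the set of pairs not blocked by $A_j$. There are finitely many translates, so the $\cF_j$ are closed, invariant and decreasing. If all were nonempty then, by cocompactness, their intersection would be nonempty. It would contain a pair of minimal geodesics, contrary to the hypothesis.
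\end{proof}

All our random constructions rest on one count: a flat square of side $n$ contains about $n^2$ crossings, but there are essentially only $e^{O(n)}$ such squares.

\begin{lemma}\label{lem:grid}
Let $r,D\geq1$ and $L=2r+D$. There is $\kappa=\kappa(r,D)$ as follows. Suppose that $\cO$ and $\cF$ have period $\Gamma$, and that $\cO$ covers $\cF$ $r$-densely. For each $n\geq1$ there is a collection of at most $[\Delta:\Gamma]^2e^{\kappa n}$ \emph{grids}, each consisting of a parametrised pair $(\ell_0,m_0)\in\cF$ and elements $g_{ij}\in\Delta$ for $1\leq i,j\leq n$, with these properties.
\begin{enumerate}
\item Every pair in $\cF$ has a $\Gamma\times\Gamma$-translate $(\ell,m)$ that \emph{fits} some grid. This means that, for suitable parametrisations and all $i,j$, we have $(g_{ij},\ell,m)\in\cO$ and $d(m(jL),m_0(jL))\leq1$, and $g_{ij}\ell(s)=m(t)$ at an angle of at least $1/r$, where $|s-iL|,|t-jL|\leq r$. The pair $(\ell_0,m_0)$ fits its own grid.
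\item The elements of a grid are distinct, and for any two of them $g'g^{-1}$ moves some point by at most $\kappa n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The geodesic flow expands distances at most exponentially. So there is a set of $[\Delta:\Gamma]^2e^{O(n)}$ parametrised pairs $(\ell_0,m_0)\in\cF$ such that, modulo $\Gamma\times\Gamma$, the tangent vectors of any parametrised pair in $\cF$ stay within $1/r$ of those of one of them during $[0,nL]$. Let $g_{ij}$ be the element that density provides for $(\ell_0(iL+\cdot),m_0(jL+\cdot))$. This gives (1). Part (2) holds because $g_{ij}\ell_0$ meets $m_0$ only once, and $d(g_{ij}\ell_0(0),m_0(0))\leq2(nL+r)$.
\end{proof}

We finish the section by showing that a blocking set stays blocking when we discard the elements that become torsion of order dividing $7$ in $Q_q$.

\begin{lemma}\label{lem:trace}
Let $A$ be periodic and blocking. There is $r$ such that, for all large $q\in\cQ$ and all $f\in\Delta$, the crossings with $g\in A$ and $(\bar g\bar f)^7\neq1$ cover $\cG\times\cG$ $r$-densely.
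\end{lemma}

\begin{proof}
The finite set $\mathcal T=\{2\cos(j\pi/7):j\in\ZZ\}$ does not contain $0$. Fix a parametrised pair $(\ell,m)$, and $g_0\in A$ such that $g_0\ell$ crosses $m$. For large $\tau$, Lemma~\ref{lem:compact}(1) gives $g_1,\dots,g_4\in A$ with $g_i\ell(s)=m(t)$ at a definite angle, where $(s,t)$ is boundedly close to each of the four points $(\pm\tau,\pm\tau)$ in turn. Lift all five elements to $\SL_2(\RR)$. After multiplying on both sides by matrices that identify $\ell$ and $m$ with the imaginary axis, $g_i$ becomes
\[
\begin{pmatrix}e^{(t-s)/2}\cos\theta&e^{(t+s)/2}\sin\theta\\-e^{-(t+s)/2}\sin\theta&e^{(s-t)/2}\cos\theta\end{pmatrix},
\]
with $\cos\theta$ and $\sin\theta$ bounded away from $0$. Each of the four matrices has one entry of order $e^\tau$, in four different positions, and its other entries are bounded. So $g_0=\sum_{i=1}^4\beta_ig_i$, where $\beta_i\in\mathbb{Q}(\omega)$ and $\beta_i\to0$ as $\tau\to\infty$. Fix $\tau$ so large that $t_0-\sum\beta_it_i\neq0$ for all $t_0,\dots,t_4\in\mathcal T$.

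If $(\bar g_i\bar f)^7=1$ for all five $i$, then each trace of $g_if$ is congruent to an element of $\mathcal T$, and one of these nonzero numbers reduces to zero. This is possible for only finitely many $q$, independently of $f$. The same five elements give crossings for all nearby pairs, and the linear relation is preserved by translation on either side. Compactness of the space of parametrised pairs modulo a period of $A$ finishes the proof.
\end{proof}

\section{Independent blocking sets}\label{sec:blocking}

In this section we prove the following.

\begin{thm}\label{thm:sigma}
The group $\Delta$ has a subset that is periodic, independent and blocking.
\end{thm}

The basic move is to decide between $g$ and $eg$ at random, using a quotient in which $e$ has been killed. This preserves blocking for pairs of geodesics that remain quasigeodesic in the quotient, so we begin by identifying these. For $e\in E$ and a geodesic $\ell$ with endpoints $\xi,\eta$, put
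\[
\alpha_e(\ell)=\min\{\angle_{z_e}(e\xi,\eta),\ \angle_{z_e}(e\eta,\xi)\}.
\]
This is small when $\ell$ nearly doubles back on itself in $\langle e\rangle\backslash\HH$. Note that $\alpha_{geg^{-1}}(g\ell)=\alpha_e(\ell)$.

\begin{lemma}\label{lem:fold}
For every $\varepsilon>0$ there are $\lambda,\rho\geq1$ as follows. Let $\Gamma$ be a level whose nontrivial elements move every point by more than $\rho$. Let $W=\Gamma\langle e\rangle$ with $e\in E$, and let $N=\langle E\cap W\rangle$. If $\alpha_{e'}(\ell)\geq\varepsilon$ for all $e'\in E\cap W$, then
\[
d(\nu x,y)\geq d(x,y)/\lambda-\lambda\qquad\text{for all $x,y\in\ell$ and $\nu\in N$.}
\]
\end{lemma}

\begin{proof}
Suppose that $w,w'\in W\setminus\{1\}$ move a point by at most $\rho/7$. Then $w^7\in\Gamma$ is trivial, so $w\in E$. Also $w^{-i}w'\in\Gamma$ for some $0\leq i\leq6$, and this element is trivial too. Hence each ball of radius $\rho/28$ in $N\backslash\HH$ is isometric to a ball in $\HH$ or in a cone $\langle w\rangle\backslash\HH$. The cone is bi-Lipschitz to $\HH$, so these balls are $\delta$-hyperbolic for a universal $\delta$. The space $N\backslash\HH$ is simply connected, since $N$ is generated by elements with fixed points. For large $\rho$ it is therefore $300\delta$-hyperbolic, by the coarse Cartan--Hadamard theorem \cite[Theorem~A.1]{Coulon}.

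For $w\in E\cap W$ and $x,y\in\ell$ we have $d(wx,y)\geq d(x,y)-2\langle wx,y\rangle_{z_w}$. If this Gromov product is large, then $x$ and $y$ are far from $z_w$ and the angle $\angle_{z_w}(wx,y)$ is small. In that case $\ell$ passes boundedly close to $z_w$ between $x$ and $y$, and so $\alpha_w(\ell)$ is small. The Gromov product is thus bounded in terms of $\varepsilon$. Hence the image of $\ell$ in $N\backslash\HH$ is a $(1,c)$-quasigeodesic at scale $\rho/28$, with $c=c(\varepsilon)$. For large $\rho$ it is a global quasigeodesic, with constants depending only on $\varepsilon$.
\end{proof}

For $q\in\cQ$ and a subgroup $P\leqslant Q_q$ of order $7$, let
\[
\cG_q(P,\varepsilon)=\{\ell\in\cG:\alpha_e(\ell)\geq\varepsilon\text{ for all $e\in E$ with $\bar e\notin P$}\}.
\]
A \emph{$q$-box of type $(P,P')$} is a set $\cG_q(P,1/k)\times\cG_q(P',1/k)$ with $k\in\mathbb N$. There are countably many $q$-boxes, and they are closed and periodic.

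\begin{lemma}\label{lem:dichotomy}
Let $V$ be blocking with period $\Gamma$, and let $q\in\cQ$ satisfy $|Q_q|>[\Delta:\Gamma]$. If $\ell$ and $m$ are minimal, then $\Delta\ell\times\Delta m$ is either blocked by $V\cap\Gamma_q$ or contained in a finite union of $q$-boxes.
\end{lemma}

\begin{proof}
Let $\Gamma'=\Gamma\cap\Gamma_q$, let $M$ be the closure of $\Gamma'\ell$, and let $R\leqslant\Delta$ be the stabiliser of $M$. The $\Delta$-translates of $M$ are minimal for $\Gamma'$, so they are equal or disjoint.

Suppose that $\bar R=Q_q$. Since $Q_q$ is simple and $|Q_q|>[\Delta:\Gamma]$, the normal subgroup $R\cap\Gamma$ of $R$ also maps onto $Q_q$. So $\Gamma\leqslant R$, and $\Gamma$ preserves every translate of $M$. Given $(\ell',m')\in\Delta\ell\times\Delta m$, choose $g\in V$ such that $g\ell'$ crosses $m'$, and $\gamma\in\Gamma$ with $g\gamma\in\Gamma_q$. Then $g\ell'$ lies in the closure of $g\gamma\Gamma'\ell'$, and $g\gamma\Gamma'\subseteq V\cap\Gamma_q$. Thus $V\cap\Gamma_q$ blocks $(\ell',m')$.

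Suppose instead that $\bar R$ is proper. By Lemma~\ref{lem:congruence}(2), its elements of order $7$ lie in one subgroup $P\leqslant Q_q$ of order $7$. We claim that $\ell\in\cG_q(P,\varepsilon)$ for some $\varepsilon>0$. If not, then since $E$ has finitely many $\Gamma'$-conjugacy classes, there are $e\in E$ with $\bar e\notin P$ and $\ell'\in M$ with $\alpha_e(\ell')=0$. Now $e\ell'$ is asymptotic to $\ell'$, so $eM$ meets $M$. Hence $e\in R$, a contradiction. It follows that $u\ell\in\cG_q(\bar uP\bar u^{-1},\varepsilon)$ for all $u\in\Delta$.

The same alternative holds for $m$, and the lemma follows.
\end{proof}

For $U\subseteq\Delta$, we say that $e\in E$ is \emph{$U$-active at $g$} if $e^jg\in U$ for some $1\leq j\leq6$. Only active elements matter when we look for an independent subset of $U$. The next lemma makes the troublesome elements inactive.

\begin{lemma}\label{lem:pool}
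Let $A_1,\dots,A_k$ be periodic and blocking. For all large $q\in\cQ$ there is a set $C\subseteq\Delta$ with period $\Gamma_q$, such that $\Gamma_q\cap EC=\emptyset$ and the following holds. For subgroups $P,P'\leqslant Q_q$ of order $7$, let $\cO(A_h,P,P')$ be the set of crossings $(g,\ell,m)$ with $g\in A_h\cap C$ such that every $e$ that is $C$-active at $g$ satisfies
\[
\bar e\notin P'\cup\bar gP\bar g^{-1}\qquad\text{and}\qquad em\neq g\ell.
\]
Then each $\cO(A_h,P,P')$ is open and periodic, and covers $\cG\times\cG$.
\end{lemma}

\begin{proof}
Suppose that $e\in E$ and that $em$ crosses $m$ at a point $o$, at an angle of at least $1/r$. Then $e$ is a translation along $m$ by some $t$, followed by a rotation about $o$ by some $\theta$, and its trace is $\pm2\cos(\theta/2)\cosh(t/2)$. As $e$ is elliptic, $t$ is bounded in terms of $r$, and hence so is $d(z_e,o)$. In particular, near a given crossing only finitely many $e$ can satisfy $em=g\ell$. So the sets in the statement are open, and they are clearly periodic.

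Apply Lemma~\ref{lem:trace} to each $A_h$ with $f=1$. Then apply Lemma~\ref{lem:grid} with $D=1$ and $n=\lfloor c_0\log q/2\kappa\rfloor$; here $r$ and $\kappa$ do not depend on $q$. The elements of each grid lie in $A_h$, have distinct images in $Q_q$, and satisfy $\bar g^7\neq1$. The number of choices of $h$, a grid, $P$ and $P'$ is at most $e^{\kappa'n}$, with $\kappa'$ independent of $q$.

Fix one such choice. Let $E_j$ consist of the $e\in E$ with $z_e$ within a fixed distance of $m_0(jL)$. By the first paragraph we can choose this distance, in terms of $r$, so that $em=g_{ij}\ell$ implies $e\in E_j$ for every pair $(\ell,m)$ fitting the grid. For $g=g_{ij}$ put
\[
J(g)=\big((P'\cup\bar E_j)\bar g\cup\bar gP\big)\setminus\{\bar g\}.
\]
There is $K=K(r)$ such that $|J(g)|\leq K$, and such that for fixed $j$ each element of $Q_q$ lies in at most $K$ of the sets $J(g_{ij})$.

Form $\bar C\subseteq Q_q$ by including each $y$ with $y^7\neq1$ independently with probability $p$, and let $C$ be its preimage. Then $\Gamma_q\cap EC=\emptyset$. Call $g$ \emph{spoiled} if $J(g)$ meets $\bar C$. It suffices to show that, with positive probability, for every choice the grid has an unspoiled element in $C$.

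A directed graph of out-degree at most $K$ is $(2K+1)$-colourable. So the grid has a subset $I$ of size at least $n^2/(2K+1)$ with $\bar g'\notin J(g)$ for all $g,g'\in I$. If half of $I$ is spoiled, then for some $j$ the set $\bar C$ contains at least $n/(4K^2+2K)$ elements of $\bigcup_iJ(g_{ij})$. This has probability at most
\[
n\,2^{Kn}p^{\,n/(4K^2+2K)},
\]
which is less than $e^{-2\kappa'n}$ for a small $p$ independent of $q$. Which elements of $I$ are spoiled is independent of which lie in $C$. The probability of failure for some choice is therefore at most
\[
e^{\kappa'n}\big(e^{-2\kappa'n}+(1-p)^{n^2/(4K+2)}\big),
\]
and this tends to $0$ as $q\to\infty$.
\end{proof}

\begin{defn}[Tame cover]
Let $U\subseteq\Delta$ be periodic, let $\cF$ be a closed periodic set of pairs, and let $\cO$ be an open periodic set of crossings that covers $\cF$. We call $(\cO,\cF)$ a \emph{$U$-tame cover} if there is $\varepsilon>0$ as follows. Whenever $(g,\ell,m)\in\cO$ and $(\ell,m)\in\cF$, we have $g\in U$, and every $e$ that is $U$-active at $g$ satisfies
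\[
\alpha_e(g\ell)\geq\varepsilon,\qquad\alpha_e(m)\geq\varepsilon,\qquad em\neq g\ell.
\]
\end{defn}

\begin{prop}\label{prop:thin}
Given finitely many $U$-tame covers, there is a periodic independent set $Z\subseteq U$ such that $\cO|Z$ covers $\cF$ for each of the given covers $(\cO,\cF)$.
\end{prop}

\begin{proof}
In this proof, active means $U$-active at $g$.

\medskip
\underline{\emph{Step 1:}} clean crossings.

Fix one of the covers, and let $\Gamma$ be a period of $U$, $\cO$ and $\cF$. Call $(g,\ell,m)\in\cO$ \emph{$\delta$-clean} if $\alpha_e(\ell^*)\geq\delta$ for every active $e$ and each of the four geodesics $\ell^*$ joining an endpoint of $g\ell$ to an endpoint of $m$. Let $\cO^\delta$ be the interior, in $\Delta\times\cF$, of the set of $\delta$-clean crossings over $\cF$.

We claim that a crossing $(g,\ell,m)\in\cO$ over $\cF$ lies in some $\cO^\delta$ provided that
\begin{equation}\label{eq:clean}
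\text{no active $e$ sends an endpoint of $m$ to an endpoint of $g\ell$.}
\end{equation}
Otherwise there are $(\ell_n,m_n)\to(\ell,m)$ in $\cF$, active elements $e_n$, and endpoints $\xi_n$ of $g\ell_n$ and $\eta_n$ of $m_n$, such that the angle at $z_{e_n}$ between $e_n\eta_n$ and $\xi_n$ tends to $0$. We may assume that $\xi_n\to\xi$ and $\eta_n\to\eta$. Let $\xi'$ and $\eta'$ be the other endpoints of $g\ell$ and $m$. By \eqref{eq:clean} the sequence $e_n$ has no constant subsequence, so we may assume that $z_{e_n}\to\zeta\in\partial\HH$. Any two endpoints whose limits differ from $\zeta$ subtend an angle at $z_{e_n}$ that tends to $0$. If $\zeta\notin\{\xi,\eta'\}$, this gives $\alpha_{e_n}(m_n)\to0$. Otherwise $\zeta\notin\{\eta,\xi'\}$, and $\alpha_{e_n}(g\ell_n)\to0$. Both contradict tameness.

Next we claim that $\bigcup_\delta\cO^\delta$ covers $\cF$. If not, the uncovered pairs include a product $M_1\times M_2$ of minimal closed $\Gamma$-invariant sets. Take $(g,\ell,m)\in\cO$ over this product. If $\ell$ and $m$ are both axes of elements of $\Gamma$, then \eqref{eq:clean} follows from $em\neq g\ell$, as axes with a common endpoint coincide.

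So suppose that $M_2$ contains no axis; the case of $M_1$ is the same. The geodesics of $M_2$ with a given endpoint $\xi$ form a closed set with empty interior in $M_2$. Indeed, otherwise infinitely many elements of $\Gamma$ send $m$ into this set, by minimality. Then $\xi$ is fixed by a nontrivial element of $\Gamma$, whose axis lies in $M_2$. By Baire's theorem we can perturb $m$ in $M_2$ so that its endpoints avoid the $\Delta$-orbits of the endpoints of $\ell$. Again \eqref{eq:clean} holds, and this contradiction proves the claim.

By Lemma~\ref{lem:compact}(1), there are $\delta$ and $r$ such that $\cO^\delta$ covers $\cF$ $r$-densely, for each of the given covers.

\medskip
\underline{\emph{Step 2:}} grids survive in the quotients.

Take $\lambda,\rho$ from Lemma~\ref{lem:fold} for $\varepsilon=\delta$. From now on let $\Gamma$ be a period of all the data whose nontrivial elements move every point by more than $\rho$. List the subgroups $\Gamma\langle e\rangle$, for $e\in E$, as $W_1,\dots,W_k$, and put $N_h=\langle E\cap W_h\rangle$. If one element of $E\cap W_h$ is active at $g$ then all are, and we say that $h$ is active at $g$. This depends only on $\Gamma g$.

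We choose $D$ so that distinct elements $g,g'$ of any grid for $\cO^\delta$ satisfy
\begin{equation}\label{eq:inject}
N_hg\neq N_hg'\quad\text{whenever $h$ is active at $g$.}
\end{equation}
To see that this is possible, let $(\ell,m)$ fit the grid, with $g\ell(s)=m(t)$ and $g'\ell(s')=m(t')$. If $g'=\nu g$ with $\nu\in N_h$, then $\nu$ sends $g\ell(s')$ to $m(t')$. These two points are joined by a broken geodesic through $m(t)$ of length $|s-s'|+|t-t'|\geq D$. Its angle is at least $1/r$, so its length exceeds the distance between its ends by a bounded amount, and it lies boundedly close to one of the four geodesics $\ell^*$. Both bounds depend only on $r$. For large $D$ this contradicts Lemma~\ref{lem:fold}.

Let $\kappa=\kappa(r,D)$. The group $W_h/N_h$ is the fundamental group of the closed surface underlying $W_h\backslash\HH$, so it is linear over $\ZZ$. An element of $W_h$ that moves some point by at most $\kappa n$ is conjugate in $W_h$ to one of word length $O(n)$. Reducing modulo a suitable prime of size $e^{O(n)}$, we obtain a normal subgroup $N_h'$ of $W_h$, of index $e^{O(n)}$ and containing $N_h$, such that every element of $N_h'$ moving some point by at most $\kappa n$ lies in $N_h$. The normal core $\Gamma'$ of $\Gamma\cap\bigcap_hN_h'$ in $\Delta$ has index $e^{O(n)}$. Lemma~\ref{lem:grid}, applied with period $\Gamma'$, gives $e^{O(n)}$ grids. For these, \eqref{eq:inject} holds with $N_h'$ in place of $N_h$.

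\medskip
\underline{\emph{Step 3:}} the random choice.

Choose functions $\chi_h\colon N_h'\backslash\Delta\to\Gamma\backslash\Delta$ uniformly and independently, and put
\[
Z=\{g\in U:\chi_h(N_h'g)=\Gamma g\text{ for every $h$ that is active at $g$}\}.
\]
This set has period $\Gamma'$. Suppose that $g,eg\in Z$ with $e\in E$, and let $W_h=\Gamma\langle e\rangle$. Then $h$ is active at both elements and $N_h'g=N_h'eg$. So $\Gamma g=\Gamma eg$, which is absurd. Thus $Z$ is independent.

Each grid has at least $n^2/[\Delta:\Gamma]$ elements in a single coset of $\Gamma$. By Step 2 these belong to $Z$ independently, each with probability at least $[\Delta:\Gamma]^{-k}$. So $Z$ misses a given grid with probability at most $e^{-cn^2}$, where $c>0$ does not depend on $n$. For large $n$, some choice of $Z$ meets every grid.
\end{proof}

We shall block the boxes one after another. The following lemma ensures that each step leaves enough room for all the later ones.

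\begin{lemma}\label{lem:step}
Let $U$ be periodic, let $T,V_1,\dots,V_k\subseteq U$ be periodic and blocking, and let $\cF$ be a closed periodic set of pairs. Suppose there is $\varepsilon>0$ such that $\alpha_e(g\ell),\alpha_e(m)\geq\varepsilon$ whenever $g\in T$, $(\ell,m)\in\cF$ and $e$ is $U$-active at $g$. Then there is a periodic independent set $T'\subseteq T$ that blocks $\cF$, such that every $V_i\setminus ET'$ is blocking.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:pool} to $T,V_1,\dots,V_k$, with $q$ so large that Lemma~\ref{lem:dichotomy} applies to every $V_i$. Put $U'=U\cap C$, and let $\cO_0$ be any one of the sets $\cO(T,P,P')$. Then $(\cO_0,\cF)$ is $U'$-tame. So is $(\cO(V_i,P,P'),\cB)$, for every $i$ and every $q$-box $\cB$ of type $(P,P')$. Enumerate the latter covers as $(\cO_j,\cB_j)$, for $j\geq1$.

We define periodic sets $T=T_0\supseteq T_1\supseteq\cdots$ such that $\cO_0|T_j$ covers $\cF$. Given $T_{j-1}$, apply Proposition~\ref{prop:thin} to $(\cO_0|T_{j-1},\cF)$ and $(\cO_j,\cB_j)$. This gives an independent set $Z_j$, and we put $T_j=T_{j-1}\cap Z_j$.

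Fix $i$. The periodic sets $V_i\setminus ET_j$, for $j\geq1$, increase with $j$. They contain $V_i\cap\Gamma_q$, because $T_j\subseteq C$. The $j$th one contains $V_i\cap Z_j$, because $Z_j$ is independent and contains $T_j$. Hence every $q$-box is blocked by one of them. By Lemmas~\ref{lem:dichotomy} and~\ref{lem:compact}(2), the set $V_i\setminus ET_j$ is blocking for all large $j$. Take $T'=T_j$ for a $j$ that works for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sigma}]
By Lemma~\ref{lem:delta} we may apply Lemmas~\ref{lem:dichotomy} and~\ref{lem:pool} to the set $\Delta$, for some large $q$. Let $C$ be the resulting set. Let $V(P,P')$ consist of those $g\in C$ such that $\bar e\notin P'\cup\bar gP\bar g^{-1}$ for every $e$ that is $C$-active at $g$. These finitely many sets are periodic and blocking. Enumerate the $q$-boxes as $\cB_1,\cB_2,\dots$.

We construct periodic independent sets $\Gamma_q=A_0\subseteq A_1\subseteq\cdots$ and periodic sets $C=U_0\supseteq U_1\supseteq\cdots$, such that $U_j\cap EA_j=\emptyset$ and every $U_j\cap V(P,P')$ is blocking. Suppose that $\cB_j$ has type $(P_j,P_j')$. Apply Lemma~\ref{lem:step} with
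\[
U=U_{j-1},\qquad T=U_{j-1}\cap V(P_j,P_j'),\qquad\cF=\cB_j,
\]
and with the sets $U_{j-1}\cap V(P,P')$ as the $V_i$. Its hypothesis holds by the definition of a box. Put $A_j=A_{j-1}\cup T'$ and $U_j=U_{j-1}\setminus ET'$. These sets have the required properties, and $A_j$ blocks $\cB_j$. By Lemmas~\ref{lem:dichotomy} and~\ref{lem:compact}(2), some $A_j$ is blocking.
\end{proof}

\section{A surface bundle containing a triangle}\label{sec:surface}

We now build the surface to which the Galois argument will apply. The three sides of a triangle are indexed modulo $3$, and paths are composed from left to right.

\begin{thm}\label{thm:surface}
There is a smooth complex projective surface $X$ with a holomorphic submersion onto a curve $B$, where $B$ and the fibres are connected of genus at least two, with the following properties.
\begin{enumerate}
\item The universal cover of $X$ has an invariant $\operatorname{CAT}(0)$ metric, and $\pi_1X$ is hyperbolic.
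\item There are smooth connected curves $B_1,B_2,B_3\subseteq X$, unramified over $B$, distinct points $p_i\in B_{i-1}\cap B_i$, and paths $\gamma_i$ in $B_i$ from $p_i$ to $p_{i+1}$, such that $\gamma_1\gamma_2\gamma_3$ is null-homotopic in $X$.
\item Let $L_i\leqslant\pi_1(X,p_1)$ be the image of $\pi_1(B_i,p_i)$, transported along $\gamma_1\cdots\gamma_{i-1}$. Then $L_1,L_2,L_3$ have pairwise trivial intersections.
\end{enumerate}
\end{thm}

For $g\in\Delta$, let $D_g=\{(z,gz)\}\subseteq\HH\times\HH$. These graphs form a locally finite family of totally geodesic complex curves. Distinct graphs $D_g$ and $D_h$ meet exactly when $gh^{-1}\in E$, and then in one point. Put $h_1=1$, $h_2=a$ and $h_3=ab$. The curves $D_{h_i}$ meet pairwise, over the points $z_a,z_b,z_{ab}$, and so they carry the sides of a geodesic triangle. Fix a closed ball $\mathbb B$ containing this triangle.

Let $\Sigma$ be given by Theorem~\ref{thm:sigma}. Apply Lemma~\ref{lem:trace} with $f=h^{-1}$, successively for each of the finitely many $h$ such that $D_h$ meets $\mathbb B$. In this way we shrink $\Sigma$, keeping it periodic and blocking, so that
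\begin{equation}\label{eq:avoid}
D_g\cap(\mathbb B\cup D_{h_1}\cup D_{h_2}\cup D_{h_3})=\emptyset\qquad\text{for all }g\in\Sigma.
\end{equation}
Write $\Sigma$ as a union of cosets $\Sigma_1,\dots,\Sigma_k$ of a level $\Gamma$, and let $S=\Gamma\backslash\HH$. The curves $D_g$ with $g\in\Sigma_j$ project to the graph $\cD_j\subseteq S\times S$ of an automorphism. Since $\Sigma$ is independent, the $\cD_j$ are disjoint. Let $\cD$ be their union.

\begin{defn}[Admissible cover]
An \emph{admissible cover} is a connected complex surface $X$ with a finite holomorphic map $\varphi\colon X\to S\times S$ that is unramified outside a union of components of $\varphi^{-1}(\cD)$. Near these components we require it to have the form $(x,y)\mapsto(x,y^2)$, where $x$ is a coordinate on the first factor and the second coordinate vanishes on $\cD$.
\end{defn}

We give an admissible cover the pulled-back length metric, and write $\Phi\colon\widetilde X\to\HH\times\HH$ for the lift of $\varphi$. A cover of a nonpositively curved manifold branched along a totally geodesic submanifold of codimension two is nonpositively curved \cite[\S4.4]{Gromov}; see \cite{Stadler} for the present local model. So $\widetilde X$ is $\operatorname{CAT}(0)$. Since $\Phi$ preserves lengths, any continuous lift of a convex subset of $\HH\times\HH$ is an isometric embedding.

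The flats of $\HH\times\HH$ are the products $\ell\times m$. For $g\in\Sigma$, the curve $D_g$ meets such a flat in a line if $g\ell=m$, transversely in a point if $g\ell$ crosses $m$, and otherwise not at all. We call these lines \emph{walls} and these points \emph{punctures}. The walls of a flat are parallel, and cut it into closed \emph{tiles}, which are strips, half-planes or the whole flat. A tile is \emph{pierced} if it contains a puncture. A \emph{band} is a maximal union of consecutive unpierced strips, and a \emph{cross-section} is the intersection of a band with a line $\{z\}\times m$. We record four facts.
\begin{enumerate}
\item[(a)] A continuous lift of a neighbourhood of a puncture in a flat cannot send the puncture to a ramification point. This is because there is no continuous square root near $0\in\mathbb C$.
\item[(b)] Every sufficiently large disc in a flat contains a puncture, by Lemma~\ref{lem:compact}(1). So every unpierced tile is a strip.
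\item[(c)] If a strip in $\ell\times m$ lies between the walls of $g$ and $g'$, then $\ell$ is the axis of $g^{-1}g'$, whose translation length is proportional to the width. So there are finitely many $\Gamma\times\Gamma$-orbits of strips of bounded width, and each strip is translated along itself by an element of $\Gamma\times\Gamma$.
\item[(d)] A band contains at most one wall from each coset $\Sigma_j$. Indeed, if $g,g'\in\Sigma_j$ give distinct walls, then the translates of the region between them by powers of $(1,g'g^{-1})\in\Gamma\times\Gamma$ cover the flat, so the region contains a puncture.
\end{enumerate}

A flat of $\widetilde X$ could fold back and forth within a band. The second part of the next proposition prevents this, and it is the reason that we do not simply take a double cover branched along $\cD$.

\begin{prop}\label{prop:tower}
There is an admissible cover $X$ such that no pierced tile lifts continuously to $X$, and such that for every cross-section $I$ the components of the finite graph $I\times_{S\times S}X$ are trees.
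\end{prop}

\begin{proof}
For $0\leq i\leq k$ we construct an admissible cover $X_i$ and, for $i<j\leq k$, a nonempty union $Y_i^j$ of unramified components of the preimage of $\cD_j$, such that:
\begin{enumerate}
\item[$(1_i)$] every lift of a pierced tile to $X_i$ sends some puncture into $\bigcup_{j>i}Y_i^j$;
\item[$(2_i)$] for every cross-section $I$, each component of $I\times_{S\times S}X_i$ is a tree with at most one point in each $Y_i^j$.
\end{enumerate}
Then $X_k$ is the required cover. By (d) we may take $X_0=S\times S$ and $Y_0^j=\cD_j$.

Suppose that $X=X_{i-1}$ and $Y^j=Y_{i-1}^j$ are given. Both conditions pass to connected finite unramified covers, taking full preimages of the $Y^j$. The map from $X$ to the first factor is a submersion, so $X$ is an aspherical surface bundle over a surface. Its fundamental group is therefore good in the sense of Serre \cite[I.2.6]{SerreGC}, and every class in $H^2(X;\ZZ/2)$ dies in a finite cover. So we may assume that the line bundle of $Y^i$ is a square. Then there is a double cover $X'\to X$ branched along $Y^i$.

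Let $Y=\bigcup_{j>i}Y^j$, with preimage $Y'\subseteq X'$. The components of $Y'$ are unramified over the first factor $S$. After pulling back along a finite regular cover of $S$ that dominates all of them, we may assume that $Y'\to Y$ is a trivial double cover. By $(1_{i-1})$ and (a),
\begin{equation}\label{eq:hit}
\text{every lift of a pierced tile to $X'$ sends some puncture into $Y'$.}
\end{equation}

For $q\in\cQ$, let $X(q)$ be a component of the pullback to $X$ of the cover of $S\times S$ with group $(\Gamma\cap\Gamma_q)^2$. Let $X_i\to X(q)$ be the pullback of $X'\to X$. For each component of the preimage of $Y$ in $X(q)$, \emph{select} one of its two lifts to $X_i$, uniformly and independently. Let $Y_i^j$ be the union of the selected curves over $\cD_j$.

Condition $(2_i)$ holds for every selection. Indeed, a tree for $X(q)$ contains at most one branch point, so its preimage consists of two copies of it, either disjoint or joined at a point. Its point over $Y^j$, if there is one, has exactly one selected lift. If $i=k$, then $(1_i)$ is \eqref{eq:hit}.

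For $i<k$ we show that $(1_i)$ holds with positive probability for a suitable $q$. We work in the common universal cover $\widetilde X'$ of $X'$ and $X_i$, and write $\widetilde Y'$ for the preimage of $Y'$. Each component of $\widetilde Y'$ lies over some $D_g$. Components for which the elements $\bar g\in Q_q$ are distinct are selected independently, each with probability $1/2$.

\medskip
\underline{\emph{Case 1:}} wide tiles.

There is $w$ such that every lift of a flat disc of radius $w$ sends into $\widetilde Y'$ a puncture whose crossing angle is at least $1/w$. Otherwise a limit of counterexamples is a lift of a whole flat. By (b) and \eqref{eq:hit} it sends a puncture into $\widetilde Y'$. By transversality, and since $\widetilde Y'$ is open in the preimage of $\cD$, nearby lifts do the same at nearly the same angle, a contradiction. For the same reasons there is $\delta>0$ as follows. If two lifted flat discs of radius $w+1$ are pointwise $\delta$-close, then the component found in the central $w$-disc of the first also contains the image of a puncture of the second.

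Consider lifts of flat rectangles with sides $w_0\leq n$, where $w_0\geq 2w+2$ and $n=\lfloor c\log q\rfloor$. By convexity of the $\operatorname{CAT}(0)$ metric, two such lifts are pointwise $\delta$-close if their corners are. Modulo $\pi_1X_i$, they therefore fall into at most $q^6e^{\kappa n}$ classes of $\delta$-close lifts, with $\kappa$ independent of $w_0$ and $q$. A rectangle contains $c'w_0n$ disjoint discs of radius $w+1$, where $c'=c'(w)>0$. So each class has this many components of $\widetilde Y'$, over distinct curves $D_g$, that all its members meet at punctures. For two of these elements, $g'g^{-1}$ moves a point by $O(n)$. By Lemma~\ref{lem:congruence}(1) we can choose $c$, independently of $w_0$, so that they have distinct images in $Q_q$.

The probability that some lifted rectangle sends no puncture to a selected curve is at most $q^6e^{\kappa n}2^{-c'w_0n}$. Fix $w_0$ so large that this tends to $0$ as $q\to\infty$. This deals with all tiles except strips of width less than $w_0$.

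\medskip
\underline{\emph{Case 2:}} narrow pierced strips.

By (a), the interior of a lifted strip avoids the ramification locus, so a strip has finitely many lifts to $X'$. By (c), the lifts of narrow pierced strips to $\widetilde X'$ form finitely many $\pi_1X'$-orbits. Moreover, each is preserved by an element of $\pi_1X'$ that covers a translation $(\gamma,\gamma')$ of the strip. By \eqref{eq:hit} the puncture of some $g$ is sent into $\widetilde Y'$. So are the punctures of the distinct elements $g_t=(\gamma')^tg\gamma^{-t}$, for $t\in\ZZ$.

We have $\bar g_t=\bar g_{t'}$ only if $g^{-1}g_{t-t'}\in\Gamma_q$. Let $x$ be large. By Lemma~\ref{lem:congruence}(1), for all but $O(\log^4x)$ primes $q\in\cQ$ the elements $\bar g_t$ with $0\leq t\leq\log^2x$ are distinct, in each of the finitely many orbits. By the prime number theorem for arithmetic progressions we can choose such a $q$ in $[x,2x]$. There are $O(q^6)$ orbits of these lifted strips under $\pi_1X_i$. The probability that one of them sends no puncture to a selected curve is $O(q^62^{-\log^2x})$, which tends to $0$.

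\medskip
For large $x$, some selection succeeds in both cases. This completes the induction.
\end{proof}

\begin{lemma}\label{lem:noflat}
If $X$ is as in Proposition~\ref{prop:tower}, then $\pi_1X$ is hyperbolic.
\end{lemma}

\begin{proof}
By the flat plane theorem \cite[III.H.1.5]{BH}, it suffices to rule out an isometric embedding $\psi\colon\RR^2\to\widetilde X$. The components of the ramification locus are convex and negatively curved. So their preimages under $\psi$ form a locally finite family of disjoint points, segments, rays and lines. Away from these, $\Phi\psi$ is locally the restriction of an isometry from $\RR^2$ onto a flat.

Cut $\RR^2$ along the lines of the family, and let $\Omega$ be one of the resulting closed pieces. The points, segments and rays do not disconnect its interior. Hence $\Phi\psi$ maps $\Omega$ isometrically into a single flat, sending its boundary lines to walls. The image is a union of tiles. These lift to $X$, so they are unpierced strips. A wall determines the flat containing it, so the whole image of $\Phi\psi$ lies in one band. In particular every piece $\Omega$ is a strip.

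Let $I$ be a cross-section of this band. The preimage $(\Phi\psi)^{-1}(I)$ crosses each piece in a segment, and meets each cutting line in one point. It is therefore connected and unbounded, and so is its image under $\psi$. But each component of $\Phi^{-1}(I)$ covers a component of $I\times_{S\times S}X$, which is a finite tree, and so it is compact. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Take $X$ from Proposition~\ref{prop:tower}. It is projective, being finite over $S\times S$. Let $X\to B\to S$ be the Stein factorisation of the submersion to the first factor. Then $B\to S$ is unramified, and $X\to B$ is a submersion whose fibres are connected branched covers of $S$. Lemma~\ref{lem:noflat} gives (1).

By \eqref{eq:avoid}, the ball $\mathbb B$ lifts to $\widetilde X$, and the triangle lifts with it. Also by \eqref{eq:avoid}, the curve $D_{h_i}$ has a lift $\widetilde B_i$ containing the corresponding side. Its image $B_i\subseteq X$ is a smooth compact curve, unramified over $B$. Let $p_i$ and $\gamma_i$ be the images of the vertices and sides of the lifted triangle. The $p_i$ are distinct because $z_a,z_b,z_{ab}$ lie in distinct $\Delta$-orbits. This gives (2). Finally, $L_i$ is the stabiliser of $\widetilde B_i$. For $i\neq j$ the intersection $\widetilde B_i\cap\widetilde B_j$ is a single point, which $L_i\cap L_j$ must fix. This gives (3).
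\end{proof}

\section{Failure of separability}\label{sec:galois}

We keep the notation of Theorem~\ref{thm:surface}, put $G=\pi_1(X,p_1)$, and let $F_0$ be the fibre through $p_1$. Since $G$ is hyperbolic and $\pi_1B$ is torsion-free, the monodromy $\pi_1B\to\Mod(F_0)$ is injective with convex cocompact image. The Birman exact sequence then embeds $G$ in $\Mod(F_0,*)$.

\begin{prop}\label{prop:galois}
There is a subgroup of $G$ that is convex cocompact in $\Mod(F_0,*)$ and is not separable in $G$.
\end{prop}

\begin{proof}
Each $L_i\cong\pi_1B_i$ projects isomorphically to a finite index subgroup of $\pi_1B$. Forgetting the marked point gives an equivariant Lipschitz map of curve graphs, so $L_i$ is convex cocompact in $\Mod(F_0,*)$. By Lemma~\ref{lem:free}, there are finite index subgroups $L_i'\leqslant L_i$ that generate a convex cocompact subgroup $H=L_1'*L_2'*L_3'$. Suppose for a contradiction that every finite index subgroup of $H$ is separable in $G$. Then the map $\widehat H\to\widehat G$ of profinite completions is injective.

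Choose a finitely generated field $K\subseteq\mathbb C$ over which $X$, the $B_i$ and the $p_i$ are defined. For a smooth projective geometrically connected variety over $K$, the group $\Gal(\overline K/K)$ acts continuously on the set of \'etale paths between any two rational points. This action respects composition of paths and morphisms over $K$. The set of \'etale paths is the profinite completion of the set of homotopy classes of topological paths; see \cite[\S10]{Deligne}. Thus for $\sigma\in\Gal(\overline K/K)$ we can write
\[
\sigma(\gamma_i)=x_i(\sigma)\gamma_i,\qquad x_i(\sigma)\in\widehat{\pi_1}(B_i,p_i).
\]
Let $y_i(\sigma)\in\widehat{L_i}$ be the transport of $x_i(\sigma)$ along $\gamma_1\cdots\gamma_{i-1}$. Applying $\sigma$ to the relation $\gamma_1\gamma_2\gamma_3=1$ gives
\begin{equation}\label{eq:relation}
y_1(\sigma)\,y_2(\sigma)\,y_3(\sigma)=1\qquad\text{in }\widehat G.
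\end{equation}
The maps $y_i$ are continuous and $y_i(1)=1$. So after replacing $K$ by a finite extension, we have $y_i(\sigma)\in\widehat{L_i'}$ for all $\sigma$. Then \eqref{eq:relation} holds in $\widehat H$. Applying the retraction $\widehat H\to\widehat{L_1'}$ gives $y_1(\sigma)=1$. In other words, $\gamma_1$ is a Galois invariant \'etale path in $B_1$.

Let $J$ be the Jacobian of $B_1$, and let $\iota\colon B_1\to J$ be the Abel--Jacobi embedding with $\iota(p_1)=0$. For $n\geq1$, lift $\iota(\gamma_1)$ through the cover $J\to J$ given by multiplication by $n$, starting at $0$. The path and the starting point are Galois invariant, so the endpoint lies in $J(K)$. Hence $\iota(p_2)\in nJ(K)$ for every $n$. The group $J(K)$ is finitely generated \cite{LN}, so $\iota(p_2)=0$. This contradicts $p_1\neq p_2$.
\end{proof}

It remains to pass to closed surfaces, and from non-separability to density. The second step adapts the arguments that relate engulfing to separability in hyperbolic groups; compare \cite{Minasyan}.

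\begin{lemma}\label{lem:dense}
Let $F$ be closed of genus at least three. If $\Mod(F)$ has a non-separable convex cocompact subgroup, then it has a profinitely dense one.
\end{lemma}

\begin{proof}
Let $H$ be convex cocompact, and let $g\notin H$ lie in its profinite closure. Let $s_1,\dots,s_r$ generate $\Mod(F)$, let $o$ be a vertex of the curve graph $\cC$, and put
\[
Y=(H\cup Hg\cup g^{-1}H\cup g^{-1}Hg)\setminus\{1\}.
\]
We use three standard facts. The boundary $\partial\cC$ is perfect and not compact. Fixed pairs of pseudo-Anosov elements are dense in $\partial\cC\times\partial\cC$. Finally, as $\Mod(F)$ has no nontrivial finite normal subgroup, each nontrivial element has nowhere dense fixed set in $\partial\cC$ \cite{AD}.

The closure of $Yo$ in $\cC\cup\partial\cC$ is compact. So there is a nonempty open set $O\subseteq\partial\cC$ such that $\langle yo,\xi\rangle_o$ is bounded for $y\in Y$ and $\xi\in O$. Since $Y=Y^{-1}$, the broken path from $\xi$ through $o$ and $yo$ to $y\xi$ is a uniform quasigeodesic for all but finitely many $y\in Y$. Shrinking $O$, we may thus assume that no element of $Y$ fixes a point of $O$. Choose pseudo-Anosov elements $f_1,\dots,f_{2r}$ with attracting points in $O$, whose repelling points $\eta_i$ satisfy
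\begin{equation}\label{eq:repel}
s\eta_i\neq\eta_{i'}\qquad\text{for $i\neq i'$ and $s\in\{1,s_1^{\pm1},\dots,s_r^{\pm1}\}$.}
\end{equation}

Put $x_i=f_i^n$, and call $[y]_i=x_i^{-1}yx_i$, for $y\in Y$, a \emph{block of index $i$}. The broken paths through $x_io$, $o$, $yo$ and $yx_io$ are quasigeodesics with constants independent of $y$ and $n$. Hence $d(o,[y]_io)$ is coarsely comparable to $n+d(o,yo)$. Also $[y]_io\to\eta_i$ as $n\to\infty$, uniformly in $y$. Let $H^*$ be generated by the subgroups $x_i^{-1}Hx_i$, for $1\leq i\leq2r$, and the elements
\[
w_j=[g]_j\,s_j\,[g^{-1}]_{r+j},\qquad1\leq j\leq r.
\]

Take a reduced word in the abstract free product of these subgroups and the free group on the $w_j$, and merge adjacent blocks of equal index. Each merged block is $[y]_i$, where $y$ is one of $h$, $hg$, $g^{-1}h$ and $g^{-1}hg$ for some $h\in H$, and $h\neq1$ in the first and last cases. As $g\notin H$, we always have $y\in Y$. So the word becomes a product of blocks in which consecutive blocks have distinct indices and are separated by at most one letter $s_j^{\pm1}$.

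By \eqref{eq:repel}, the Gromov products at the corners of the corresponding broken path are bounded independently of large $n$, while the blocks become arbitrarily long. For large $n$ the path is therefore a uniform quasigeodesic. Thus $H^*$ is the free product, and its orbit map is a quasi-isometric embedding.

The profinite closure of $H^*$ is a subgroup. It contains $[g]_i$ for every $i$, and it contains the $w_j$. So it contains every $s_j$.
\end{proof}

We conclude by proving the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be the subgroup from Proposition~\ref{prop:galois}. It is not separable in $G$, and so not in $\Mod(F_0,*)$. Let $F_0$ and $F$ have genus $g_0$ and $g$, with $g$ large. Write
\[
2g-2=d(2g_0-1)-\nu,\qquad1\leq\nu\leq2g_0-1.
\]
Then $d\geq2\nu$ and $d-\nu$ is even. So there is an even permutation of $d$ points with $\nu$ cycles, none of length one. It is a commutator in the symmetric group. We use one handle of $F_0$ to realise this commutator, and another to make the action transitive. This gives a connected cover of $F_0$ of degree $d$, branched only over $*$ and ramified at every preimage of $*$. By the Riemann--Hurwitz formula, the covering surface is $F$.

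A quadratic differential with at most a simple pole at $*$ lifts to a holomorphic one. So pulling back embeds the Teichm\"uller space of $(F_0,*)$ isometrically in that of $F$. Lifting mapping classes embeds a torsion-free finite index subgroup $M\leqslant\Mod(F_0,*)$ in $\Mod(F)$, compatibly with this map. Hence $H\cap M$ is convex cocompact in $\Mod(F)$. It is not separable in $M$, since otherwise $H$ would be a finite union of closed cosets in $\Mod(F_0,*)$. So it is not separable in $\Mod(F)$.

Lemma~\ref{lem:dense} now gives a profinitely dense convex cocompact subgroup. It is proper, because it contains no Dehn twist.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
The group $G$ is hyperbolic and $\operatorname{CAT}(0)$ by Theorem~\ref{thm:surface}, and it is residually finite because it embeds in $\Mod(F_0,*)$. The non-separable subgroup of Proposition~\ref{prop:galois} is undistorted in $\Mod(F_0,*)$. It is therefore undistorted in $G$, and so quasiconvex. In a hyperbolic group that acts properly and cocompactly on a $\operatorname{CAT}(0)$ cube complex, all quasiconvex subgroups are separable \cite{Agol,HW}.
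\end{proof}

\begin{thebibliography}{DDLRS26}

\bibitem[AD19]{AD} C. Abbott and F. Dahmani, \emph{Property $P_{naive}$ for acylindrically hyperbolic groups}, Math. Z. 291 (2019).

\bibitem[Ago13]{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[Ati69]{Atiyah} M. F. Atiyah, \emph{The signature of fibre-bundles}, in Global Analysis, Univ. Tokyo Press, 1969.

\bibitem[BHMS24]{BHMS} J. Behrstock, M. Hagen, A. Martin and A. Sisto, \emph{A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups}, J. Topol. 17 (2024).

\bibitem[BH99]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Cou14]{Coulon} R. Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. 24 (2014).

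\bibitem[Del89]{Deligne} P. Deligne, \emph{Le groupe fondamental de la droite projective moins trois points}, in Galois groups over $\mathbb Q$, Springer, 1989.

\bibitem[DDLRS26]{DDLRS} S. Dowdall, M. G. Durham, C. Leininger, J. Russell and A. Sisto, \emph{Hierarchically hyperbolic surface-by-surface groups}, arXiv:2609.40240.

\bibitem[DT15]{DT} M. G. Durham and S. J. Taylor, \emph{Convex cocompactness and stability in mapping class groups}, Algebr. Geom. Topol. 15 (2015).

\bibitem[FM02]{FM} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem[Gro87]{Gromov} M. Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Springer, 1987.

\bibitem[Gro74]{Grossman} E. K. Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. (2) 9 (1974).

\bibitem[HS23]{HS} M. Hagen and A. Sisto, \emph{Some examples of separable convex-cocompact subgroups}, Bull. Lond. Math. Soc. 55 (2023).

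\bibitem[HW08]{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[Ham05]{Ham} U. Hamenst\"adt, \emph{Word hyperbolic extensions of surface groups}, arXiv:math/0505244.

\bibitem[KL08]{KL08} A. E. Kent and C. J. Leininger, \emph{Shadows of mapping class groups: capturing convex cocompactness}, Geom. Funct. Anal. 18 (2008).

\bibitem[KL24]{KL24} A. E. Kent and C. J. Leininger, \emph{Atoroidal surface bundles}, arXiv:2405.12067.

\bibitem[Kod67]{Kodaira} K. Kodaira, \emph{A certain type of irregular algebraic surfaces}, J. Analyse Math. 19 (1967).

\bibitem[LN59]{LN} S. Lang and A. N\'eron, \emph{Rational points of abelian varieties over function fields}, Amer. J. Math. 81 (1959).

\bibitem[LM07]{LM} C. J. Leininger and D. B. McReynolds, \emph{Separable subgroups of mapping class groups}, Topology Appl. 154 (2007).

\bibitem[Min06]{Minasyan} A. Minasyan, \emph{On residual properties of word hyperbolic groups}, J. Group Theory 9 (2006).

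\bibitem[MS23]{MS} L. Mineh and D. Spriano, \emph{Separability in Morse local-to-global groups}, arXiv preprint, 2023.

\bibitem[Ope26]{OpenAI} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, github.com/openai/math, 2026.

\bibitem[Rei06]{Reid} A. W. Reid, \emph{Surface subgroups of mapping class groups}, in Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. 74, 2006.

\bibitem[RST22]{RST} J. Russell, D. Spriano and H. C. Tran, \emph{The local-to-global property for Morse quasi-geodesics}, Math. Z. 300 (2022).

\bibitem[ST26]{ST} H. Sandhu and A. Thom, \emph{An example of a non-sofic hyperbolic group}, arXiv:2610.24836.

\bibitem[Ser64]{Serre64} J.-P. Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris 258 (1964).

\bibitem[Ser97]{SerreGC} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

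\bibitem[She24]{Shepherd} S. Shepherd, \emph{Product separability for special cube complexes}, arXiv:2412.08248.

\bibitem[Sta15]{Stadler} S. Stadler, \emph{An obstruction to the smoothability of singular nonpositively curved metrics on 4-manifolds by patterns of incompressible tori}, Geom. Funct. Anal. 25 (2015).

\end{thebibliography}

\end{document}
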